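\documentclass[conference,a4paper]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{note}
{3pt}{1pt}{}{\parindent}{\itshape}{:}{.5em}
{\thmname{#1}\thmnumber{ #2}\thmnote{ (#3)}}
\theoremstyle{note}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\sloppy
\title{Decodable Lattices in Every Norm:\\ Where Minkowski and Hlawka Part}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how dense a lattice $\Lambda\subset\R^n$ can be if all errors in a symmetric convex body $K$ must be corrected efficiently, given an oracle for the norm of $K$. Density is measured by the gap $(V(\Lambda)/\vol K)^{1/n}$. The gap is at least $1$, and the Minkowski--Hlawka theorem brings it down to $2$ when complexity is ignored. We give a multilevel construction that has a constant gap and a polynomial-time multistage decoder for every $K$. We then prove that gap $2$ is out of reach. There is a norm, within constant distortion of the Euclidean one, for which every lattice with a decoder of subexponential description length and subexponentially many oracle calls has gap above $2.15$. The converse assumes nothing about the structure of the lattice or the decoder. It rests on a differential inequality for the entropy of aliased Gaussian noise.
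\end{abstract}

\section{Introduction}

Polar lattices, introduced by Yan, Ling and Wu \cite{YLW} and developed in \cite{LYLW}, reach the Poltyrev capacity \cite{Poltyrev} of the Gaussian channel with a low-complexity decoder. They fill the levels of the construction of Forney \textit{et al.} \cite{FTC} with polar codes. On this channel, efficient decoding therefore costs nothing in density.

The random-lattice argument that polar lattices replace is far more general. By the Minkowski--Hlawka theorem \cite{Hlawka}, every symmetric convex body $K\subset\R^n$ has a lattice packing of density $2^{-n}$, and such packings can be obtained from linear codes \cite{Rush,Loeliger}. A lattice that packs $K$ corrects every error in $K$, whatever its distribution, but the theorem supplies no efficient decoder. The question is whether the theorem can be made algorithmic.

Progress has been made on particular norms, and is measured by the gap, the factor by which the decoding radius falls short of Minkowski's volume bound. Barnes--Wall lattices are decodable with Euclidean gap $O(n^{1/4})$ \cite{MN}. Ducas and Pierrot \cite{DP} obtained $O(\log n)$ in the $\ell_1$ and $\ell_2$ norms. Mook and Peikert \cite{MP} lowered the Euclidean gap to $O(\sqrt{\log n})$, and Kirshanova and Malygina \cite{KM} to $(\log n)^{\varepsilon+o(1)}$. The Minkowski--Hlawka lattices have gap $2$ in every norm.

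In this paper, we answer the question for general norms given by an oracle. The answer has two parts.
\begin{itemize}
\item \emph{Minkowski's bound is decodable up to a constant.} For every $K$, a randomized polynomial-time algorithm builds a lattice of gap $O(1)$ with a deterministic polynomial-time decoder (Theorem~\ref{thm:ach}).
\item \emph{Hlawka's bound is not decodable.} For some $K$, every lattice that has a decoder of size $2^{cn}$ making $2^{cn}$ oracle calls has gap above $2.15$ (Theorem~\ref{thm:conv}). Computation between the calls is unrestricted, and the lattice and decoder may be chosen with full knowledge of $K$.
\end{itemize}
Thus, for general norms, efficient decoding costs a factor $2^{\Theta(n)}$ in density relative to the Minkowski--Hlawka bound. We know of no earlier result showing that any loss is necessary.

The body in the converse is a ball with exponentially many random spikes. They hardly change its volume, and the oracle reveals a spike only to a query that is already correlated with it. To correct an error at the tip of a spike, the decoder must therefore extract some information about its direction from the received point alone. We show that a lattice can provide this information at all noise levels only if its volume is large.

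Several ingredients come from earlier work. The recursion in Section~\ref{sec:l1} is modeled on Spielman's codes \cite{Spielman}; see also \cite{NR}. Section~\ref{sec:ach} uses Hartzoulaki's covering estimate (see \cite{BGVV}) and the passage from coverings to random sections in \cite{LPT}. Hidden spikes are a classical source of oracle lower bounds \cite{BGKKLS}, and random modifications of the ball give geometric counterexamples in \cite{Naszodi,LiLiu}. The entropy of aliased noise is the central quantity of \cite{FTC}. Its link with estimation is as in \cite{GSV}, and the gradient of the aliased density is used for decoding in \cite{DRS}. Our change of variables is a displacement in the sense of \cite{McCann}.

Section~\ref{sec:back} fixes the model and lists the results that we quote. Section~\ref{sec:l1} builds the component lattices, and Section~\ref{sec:ach} combines them into a lattice for an arbitrary norm. Section~\ref{sec:conv} proves the converse. Section~\ref{sec:concl} states what remains open.

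\section{Background on Lattices and Decoding in a Norm}
\label{sec:back}

Let $\Lambda\subset\R^n$ be a full-rank lattice of fundamental volume $V(\Lambda)$. Let $K=-K$ be a convex body with norm $\|\cdot\|_K$. We write $|\cdot|$ for the Euclidean norm and $\cB$ for the closed Euclidean ball of radius $\sqrt n$, so that $\vol\cB\le(2\pi\e)^{n/2}$. Logarithms are natural, $n$ is large, and $c,C,C_1,C_2$ are positive absolute constants. The values of $c$ and $C$ may change between occurrences.

A \emph{decoder} $D$ is a deterministic, Borel measurable procedure that receives $y\in\R^n$, adaptively asks an oracle for values $\|q\|_K$, and outputs a point of $\Lambda$. The pair $(\Lambda,D)$ \emph{corrects} $K$ if
\[
D(\lambda+z)=\lambda\quad\text{for all }\lambda\in\Lambda,\ z\in K.
\]
The translates $\lambda+K$ are then disjoint, so the \emph{gap}
\begin{equation}
g(\Lambda,K)=\left(\frac{V(\Lambda)}{\vol K}\right)^{1/n}
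\end{equation}
is at least $1$. The packing density is $g^{-n}$. For $K=\sigma\cB$, the number $g^2$ is asymptotically the volume-to-noise ratio at noise variance $\sigma^2$.

In the construction, $K$ is given with an inscribed and a circumscribed ball. ``Polynomial'' refers to $n$ and the encoding lengths of the two radii, and approximate oracle answers suffice. In the converse the answers may be exact.

The construction uses the following known facts. Let $\Sigma$ be the covariance of the uniform distribution on $K$.
\begin{enumerate}
\item[F1)] A randomized polynomial-time algorithm finds, with probability at least $0.9$, a linear image of $K$ for which $I/2\preceq\Sigma\preceq2I$ \cite{KLS97}. Every point of such a body has length at most $3n$ \cite{KLS95}.
\item[F2)] $(\det\Sigma)^{1/2n}\le C(\vol K)^{1/n}$. This is the slicing theorem of Klartag and Lehec \cite{KL}.
\item[F3)] A convex function given by an evaluation oracle can be minimized over a ball, to any additive accuracy, in deterministic polynomial time \cite[Sect.~4.3]{GLS}.
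\item[F4)] With probability $1-o(1)$, a uniformly random matrix $A\in\{\pm1\}^{n\times n}$ has $|\det A|\ge(\sqrt n/2)^n$ \cite{TV} and operator norm at most $3\sqrt n$ \cite{Geman}.
\item[F5)] There are constants $d$ and $\alpha>0$ such that, for every large power of two $k$, one can construct in polynomial time a $0/1$ matrix $P_k$ of size $(k/2)\times k$ with the following property. Each column has at most $d$ ones, and every set $S$ of at most $\alpha k$ columns has ones in at least $\frac45d|S|$ rows \cite{CRVW}.
\end{enumerate}

\section{Component Lattices for the $\ell_1$ Norm}
\label{sec:l1}

This section constructs the lattices used on the individual levels. After rounding, an error of small $\ell_1$ norm becomes a sparse integer vector. Such a vector is determined by its syndrome, and the syndrome is protected by a lattice of half the dimension.

\subsection{Recovery of Sparse Vectors}

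The following procedure is the expander decoder of \cite{SS} in the form given in \cite{XH}.

\begin{lemma}
\label{lem:sparse}
A vector $w\in\Z^k$ with $s\le\alpha k/2$ nonzero entries can be computed from $P_kw$ in polynomial time.
\end{lemma}

\begin{proof}
Assume $s\ge1$. Keep an estimate $\hat w$, initially $0$, and the residual $P_k(w-\hat w)$. Put $S=\supp(w-\hat w)$. If $0<|S|\le\alpha k$, then by F5 at least $\frac35d|S|$ rows meet $S$ exactly once. Hence some column has more than $d/2$ rows whose residuals share one nonzero value.

Choose any column with this property and add that value to the corresponding entry of $\hat w$. The number of nonzero residuals strictly decreases, so it never exceeds its initial value, which is at most $ds$. If $|S|<2s$ before the step, then $|S|\le2s\le\alpha k$ after it. Therefore $\frac35d|S|\le ds$, and again $|S|<2s$. The procedure thus continues until $S$ is empty, which takes at most $ds$ steps.
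\end{proof}

\subsection{Recursive Construction}

\begin{lemma}
\label{lem:l1}
There is a constant $a>0$ such that, for every $k$, one can construct in polynomial time a lattice $L_k\subseteq\Z^k$ with $V(L_k)\le(4d)^{2k}$ and a polynomial-time decoder for all errors with $\|z\|_1\le ak$.
\end{lemma}

\begin{proof}
First let $k$ be a power of two. Let F5 apply for $k>k_0$, and put $a=\min\{\alpha/4,1/(4k_0)\}$. For $k\le k_0$ take $L_k=\Z^k$ and decode by rounding. Otherwise set
\[
L_k=\{x\in\Z^k:\ P_kx\in4d\,L_{k/2}\}.
\]
Then $V(L_k)\le(4d)^{k/2}V(L_{k/2})$, so $V(L_k)\le(4d)^k$ by induction. A basis is found by integer linear algebra.

Rounding $x+z$ gives $x+w$ with $w\in\Z^k$ and $|w_i|\le2|z_i|$. Thus $w$ has at most $2ak\le\alpha k/2$ nonzero entries. The vector $P_k(x+w)/(4d)$ is a point of $L_{k/2}$ plus the error $P_kw/(4d)$, whose $\ell_1$ norm is at most $ak/2$. One recursive call yields $P_kw$, and Lemma~\ref{lem:sparse} yields $w$.

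For general $k$, take a power of two $k'\in[k,2k)$ and intersect $L_{k'}$ with $\Z^k\times\{0\}$. The index does not increase, and the same decoder applies.
\end{proof}

\section{Constant-Gap Lattices for Every Norm}
\label{sec:ach}

We now treat an arbitrary $K$. The gap is invariant under linear maps, so by F1 we assume $I/2\preceq\Sigma\preceq2I$. Then $\vol K\ge c^n$ by F2. We first show that a few linear measurements locate any point of $K$ roughly. We then use these estimates in a multistage decoder.

\subsection{Random Sections}

Let $A$ be a uniformly random $n\times n$ sign matrix, and let $A^{(k)}$ consist of its first $k$ rows. Put $r=\lfloor\frac12\log_2n\rfloor$ and $n_\ell=\lceil2^{-\ell}n\rceil$ for $0\le\ell\le r$, and put $n_{r+1}=0$.

\begin{lemma}
\label{lem:section}
With probability $1-o(1)$, the following holds for all $k\in\{n_1,\dots,n_r\}$. Every $x\in K$ with $|A^{(k)}x|\le1$ satisfies $|x|\le C_1(n/k)^{3/2}\sqrt n$, where $C_1\ge1$.
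\end{lemma}

\begin{proof}
Let $\nu$ be the probability measure with density proportional to $\e^{-\|x\|_K}$. It is the law of a uniform point of $K$ multiplied by an independent Gamma$(n+1)$ variable. Its second moment is therefore $(n+1)(n+2)\tr\Sigma\le12n^3$, and the ball $G=5n\cB$ has $\nu(G)\ge1/2$.

Let $\mathcal N$ be a maximal subset of $K$ with pairwise distances greater than $s\sqrt n$, and put $b=10n/s$. The sets $bx+G$, $x\in\mathcal N$, are disjoint, and each has measure at least $\e^{-b}/2$. Hence $|\mathcal N|\le2\e^{b}$. We take $s=2000n/k$, so that $b=k/200$.

For a fixed $x_0$ and a random row $\xi$, the Paley--Zygmund inequality gives $\ip{\xi}{x_0}^2\ge|x_0|^2/2$ with probability at least $1/12$. By Chernoff's bound,
\begin{equation}
|A^{(k)}x_0|^2\ge k|x_0|^2/48
\label{eq:smallball}
\end{equation}
except with probability $\e^{-k/96}$. So \eqref{eq:smallball} holds on all of $\mathcal N$ except with probability $2\e^{-k/200}$. The sum of these probabilities is $o(1)$, since $k\ge\sqrt n$.

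Given $x$, choose $x_0\in\mathcal N$ within distance $s\sqrt n$. By F4, $|A^{(k)}x_0|\le1+3sn$. Therefore
\[
|x|\le s\sqrt n+7(1+3sn)/\sqrt k\le C_1(n/k)^{3/2}\sqrt n. \qedhere
\]
\end{proof}

\subsection{Multilevel Construction and Multistage Decoding}

Fix $A$ satisfying F4 and Lemma~\ref{lem:section}. For $0\le\ell\le r$, let $A_\ell$ consist of rows $n_{\ell+1}+1,\dots,n_\ell$ of $A$. Its number of rows $k_\ell$ satisfies
\begin{equation}
2^{-\ell-2}n\le k_\ell\le2^{1-\ell}n.
\label{eq:kl}
\end{equation}
With $C_2=9C_1$ and $\rho_\ell=4^\ell\lceil6C_2\sqrt n/a\rceil$, define
\begin{equation}
\Lambda=\{x\in\R^n:\ A_\ell x\in\rho_\ell L_{k_\ell}\text{ for }0\le\ell\le r\}.
\label{eq:lattice}
\end{equation}
By \eqref{eq:kl}, $\sum_\ell\ell k_\ell\le4n$. Hence
\[
V(\Lambda)=\frac{\prod_\ell\rho_\ell^{k_\ell}V(L_{k_\ell})}{|\det A|}
\le\frac{(C\sqrt n)^n\,4^{4n}(4d)^{2n}}{(\sqrt n/2)^n},
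\]
and the gap is bounded by an absolute constant.

Let $y=\lambda+z$ with $z\in K$. The levels are decoded in the order $r,r-1,\dots,0$. On entering level $\ell$, the decoder knows $A^{(n_{\ell+1})}z$ and computes an estimate $\hat z_\ell$ with
\begin{equation}
|z-\hat z_\ell|\le C_2\,2^{3\ell/2}\sqrt n.
\label{eq:inv}
\end{equation}
For $\ell=r$ the estimate $\hat z_r=0$ works, because $|z|\le3n$. For $\ell<r$, put $k=n_{\ell+1}$ and consider the convex function
\[
x\mapsto\|x\|_K+|A^{(k)}x-A^{(k)}z|.
\]
Its value at $z$ is at most $1$, so F3 finds a point $\hat z_\ell$ where its value is at most $2$. Lemma~\ref{lem:section} applies to $(z-\hat z_\ell)/3$ and gives \eqref{eq:inv}.

The vector $A_\ell(y-\hat z_\ell)$ equals $A_\ell\lambda\in\rho_\ell L_{k_\ell}$ plus the error $A_\ell(z-\hat z_\ell)$. By F4, \eqref{eq:kl} and \eqref{eq:inv},
\begin{align*}
\|A_\ell(z-\hat z_\ell)\|_1&\le\sqrt{k_\ell}\cdot3\sqrt n\cdot C_22^{3\ell/2}\sqrt n\\
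&\le6C_24^\ell\sqrt n\,k_\ell\le\rho_\ell\,ak_\ell.
\end{align*}
The decoder of Lemma~\ref{lem:l1} thus returns $A_\ell\lambda$, and with it $A_\ell z$. After level $0$ we know $A\lambda$, and hence $\lambda$.

Finite precision causes no difficulty. One may replace $y$ by a rational point of $y+K$ and apply the construction to $2K$, which doubles the gap. We have proved the first main result.

\begin{theorem}
\label{thm:ach}
There are an absolute constant $C$ and a randomized polynomial-time algorithm with the following property. Given an oracle for the norm of a symmetric convex body $K\subset\R^n$, it outputs, with probability at least $2/3$, a basis of a lattice $\Lambda$ and a deterministic polynomial-time decoder $D$ such that $(\Lambda,D)$ corrects $K$ and $g(\Lambda,K)\le C$.
\end{theorem}

\begin{remark}
The theorem covers all $\ell_p$ norms, the Schatten norms on matrices, and every norm whose unit ball is a polytope given by its vertices or facets. In these cases the oracle itself runs in polynomial time.
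\end{remark}

\section{The Minkowski--Hlawka Gap Is Not Decodable}
\label{sec:conv}

The converse has a geometric part and a probabilistic part. We first show that, for any lattice of small volume and any short list of guesses depending only on the coset of the error, many errors are weakly correlated with all of the guesses. We then place spikes at random, so that some spike lands on such an error. Throughout, $T=10^5$.

\subsection{Aliased Gaussian Noise}

Let $\gamma_t$ be the Gaussian measure $N(0,tI)$ on $\R^n$ and $f_t$ its density. Let $X\sim\gamma_t$. Then $Y=X\bmod\Lambda$ has density $f_{\Lambda,t}(x)=\sum_{\lambda\in\Lambda}f_t(x+\lambda)$ on the torus $\R^n/\Lambda$. Its differential entropy $h(t)$ satisfies
\begin{equation}
h(t)\le\log V(\Lambda).
\label{eq:hV}
\end{equation}
Differentiating the series gives the smooth periodic functions
\begin{align}
m(x)&=-t\nabla\log f_{\Lambda,t}(x)=\E[X\mid Y=x],\notag\\
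J(x)&=\nabla m(x)=I-\operatorname{Cov}(X\mid Y=x)/t.
\label{eq:J}
\end{align}
Put
\[
u(x)=|m(x)|^2/n,\qquad v(x)=t\,\tr(J(x)^2)/n,
\]
and let $\bar u(t)=\E u(X)$, $\bar v(t)=\E v(X)$ and $F(t)=\bar u(t)/t^2$. The density $f_{\Lambda,t}$ solves $\partial_tf=\frac12\Delta f$. The standard identities for entropy and Fisher information along the heat flow (see \cite{Villani}; the integrations by parts have no boundary terms on a torus) read
\begin{equation}
h'=nF/2,\qquad F'=-\bar v/t^3.
\label{eq:heat}
\end{equation}
The second identity is equivalent to
\begin{equation}
t\bar u'=2\bar u-\bar v.
\label{eq:ode}
\end{equation}
In particular $h$ is nondecreasing and $F$ is nonincreasing. Also $\bar u\le t$, so $F\le1/t$. From \eqref{eq:J},
\begin{equation}
\tr J=nu/t+\big(n-\E[|X|^2\mid Y]/t\big).
\label{eq:trace}
\end{equation}
The bracket has mean zero and variance at most $2n$. By the Cauchy--Schwarz inequality $\bar v\ge\bar u^2/t$, so \eqref{eq:ode} gives
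\begin{equation}
\bar u'\le2\bar u/t-\bar u^2/t^2\le1.
\label{eq:slope}
\end{equation}

\begin{lemma}
\label{lem:start}
If $\Lambda$ has minimum distance at least $2\sqrt n$, then $h(1)\ge\frac n2\log(2\pi\e)-o(n)$, uniformly in $\Lambda$.
\end{lemma}

\begin{proof}
Take $t=1-n^{-1/4}$, so that $p=\Pr(|X|\ge\sqrt n)=o(1)$. Let $Q$ be a fixed symbol if $|X|<\sqrt n$, and the coordinatewise integer part of $X$ otherwise. Reduction modulo $\Lambda$ is injective on each level set of $Q$. Hence
\[
h(1)\ge h(t)\ge h(Y\mid Q)=\tfrac n2\log(2\pi\e t)-H(Q).
\]
An integer random variable $\xi$ has $H(\xi)\le\E|\xi|+\log3$. Apply this to each coordinate of $Q$, conditionally on $|X|\ge\sqrt n$. With the Cauchy--Schwarz inequality, this gives $H(Q)\le\log2+O(n\sqrt p)=o(n)$.
\end{proof}

A \emph{probe list} of length $N$ is a $\Lambda$-periodic Borel map $W$ that assigns $N$ unit vectors to each $x\in\R^n$. The next lemma shows that, at most noise levels, a short list cannot predict more of $X$ than $m(X)$ does.

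\begin{lemma}
\label{lem:list}
Let $\eta=(\log(2N)/n)^{1/2}\le1$, and put $\zeta(t)^2=t^2\big(F(t-\eta)-F(t)+2\eta\big)$. For every $t\in[\e,T]$ and every probe list $W$ of length at most $N$,
\[
\E\max_{w\in W(X)}|\ip{w}{X-m(X)}|\le\sqrt n\,\zeta(t).
\]
Moreover, $\int_\e^T\zeta^2\,dt\le3T^3\eta$.
\end{lemma}

\begin{proof}
Let $\Theta$ record the maximizing entry of the list and the sign of the inner product. It takes at most $2N$ values. Put $\tilde m=\E[X\mid Y,\Theta]$. The signed maximizer is a function of $(Y,\Theta)$, so the left side is at most
\begin{equation}
\E|\tilde m-m|\le\big(\E|\tilde m|^2-nt^2F(t)\big)^{1/2}.
\label{eq:mtilde}
\end{equation}

Write $X=X'+G$ with independent $X'\sim\gamma_{t-\eta}$ and $G\sim\gamma_\eta$. By \eqref{eq:heat} and the monotonicity of $F$,
\begin{align*}
I(G;Y,\Theta)&\le h(t)-h(t-\eta)+\log(2N)\\
&\le n\eta F(t-\eta)/2+n\eta^2.
\end{align*}
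Since $(Y,\Theta)$ is a function of $X$, we have $\E[G\mid Y,\Theta]=(\eta/t)\tilde m$. A distribution with mean $b$ has divergence at least $|b|^2/(2\eta)$ from $\gamma_\eta$. Therefore $I(G;Y,\Theta)\ge\eta\,\E|\tilde m|^2/(2t^2)$. Substituting in \eqref{eq:mtilde} proves the first claim. The second follows from
\[
\int_\e^T\big(F(t-\eta)-F(t)\big)dt\le\int_{\e-\eta}^{\e}F\,dt\le\eta. \qedhere
\]
\end{proof}

\subsection{Hidden Errors}

The \emph{hidden set} of a probe list $W$ is
\[
\cH(W)=\{z\in\R^n:\ |\ip wz|\le\sqrt n\text{ for all }w\in W(z)\}.
\]
For $z$ in this set, no direction on the list separates $z$ from $\cB$. The following lemma is the core of the converse.

\begin{lemma}
\label{lem:hidden}
There is a constant $\delta>0$ such that the following holds for all large $n$. Let $\Lambda$ have minimum distance at least $2\sqrt n$ and
\begin{equation}
V(\Lambda)\le2.1505^n(2\pi\e)^{n/2}.
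\label{eq:dense}
\end{equation}
Then, for every probe list $W$ of length at most $\e^{\delta n}$, there is $t\in[\e,T]$ with
\[
\gamma_t(\cH(W))\ge\e^{-n/(2t)+\delta n}.
\]
\end{lemma}

\begin{proof}
Suppose not. Then along a sequence $n\to\infty$ there are such lattices, with lists of length $\e^{o(n)}$, whose hidden sets satisfy
\begin{equation}
\gamma_t(\cH)\le\e^{-n/(2t)+o(n)}\quad\text{uniformly in }t\in[\e,T].
\label{eq:small}
\end{equation}
We deduce a pointwise inequality between $u$ and $v$, integrate it, and contradict \eqref{eq:dense}.

\emph{Step 1: shrinking the predictable part.} For $0<\beta<1$ let
\[
\Phi_\beta(x)=x-\beta m(x).
\]
By \eqref{eq:J}, its Jacobian $I-\beta J$ is symmetric and at least $(1-\beta)I$. So $\Phi_\beta$ is injective. It commutes with translations by $\Lambda$, so $W\circ\Phi_\beta$ is again a probe list. Define
\[
\varrho_\beta(x)=\frac{f_t(\Phi_\beta(x))\det(I-\beta J(x))}{f_t(x)}.
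\]
A change of variables gives
\begin{equation}
\E\big[\varrho_\beta(X)\,\mathbf 1\{\Phi_\beta(X)\in\cH\}\big]\le\gamma_t(\cH).
\label{eq:cov}
\end{equation}

Fix $0<\varepsilon\le1/50$, and let $\Gamma$ be the set of multiples of $\varepsilon$ in $[1/6,1/2]$. Call $x$ \emph{typical} if all of the following hold.
\begin{enumerate}
\item[a)] $\tr J\le nu/t+\varepsilon n$.
\item[b)] $|\ip w{x-m}|\le\varepsilon\sqrt n$ for every $w\in W(\Phi_\beta(x))$ with $\beta\in\Gamma$, and also for $w=m/|m|$ if $m\ne0$.
\item[c)] For every $\beta\in\Gamma$ with $\Phi_\beta(x)\in\cH$, one has $\log\varrho_\beta\le-n/(2t)+\varepsilon n$.
\end{enumerate}
Condition a) fails for $X$ with probability $o(1)$, by \eqref{eq:trace}. So does c), by \eqref{eq:small}, \eqref{eq:cov} and Markov's inequality. The vectors in b) form a probe list of length $\e^{o(n)}$, so Lemma~\ref{lem:list} bounds the failure probability of b) by $\zeta(t)/\varepsilon$, with $\eta=o(1)$. Thus $X$ is atypical with probability at most a function $p(t)$ satisfying $\int_\e^Tp\,dt=o(1)$.

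\emph{Step 2: a pointwise inequality.} We claim that every typical $x$ satisfies
\begin{equation}
v\ge\tfrac{81}4-7u-O(\varepsilon),
\label{eq:point}
\end{equation}
with an absolute implied constant. This is trivial if $u>3$, so let $\kappa=\sqrt u\le\sqrt3$. Put $\beta_0=\max\{1/6,1-1/\kappa\}$, with $\beta_0=1/6$ if $\kappa=0$. Choose $\beta\in\Gamma$ in $[\beta_0+2\varepsilon,\beta_0+3\varepsilon]$. Then $(1-\beta)\kappa\le1-\varepsilon$. Since
\[
\Phi_\beta(x)=(x-m)+(1-\beta)m,
\]
condition b) shows that $\Phi_\beta(x)\in\cH$. So c) applies.

For $s\le\beta$ we have
\[
-\log(1-s)-s=\int_0^s\frac{\tau\,d\tau}{1-\tau}\le\frac{s^2}{2(1-\beta)}.
\]
The eigenvalues of $\beta J$ are at most $\beta$. Hence
\begin{align*}
\log\varrho_\beta\ge{}&\frac{2\beta\ip xm-\beta^2|m|^2}{2t}\\
&-\beta\tr J-\frac{\beta^2\tr(J^2)}{2(1-\beta)}.
\end{align*}
By b), $\ip xm\ge nu-\varepsilon n\kappa$. Together with a), this cancels the terms linear in $\beta$ up to $O(\varepsilon n)$, and leaves
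\[
\frac tn\log\varrho_\beta\ge-\frac{\beta^2u}2-\frac{\beta^2v}{2(1-\beta)}-O(\varepsilon).
\]
By c), the left side is at most $-\frac12+O(\varepsilon)$. Since $\beta\ge1/6$ and $|\beta-\beta_0|\le3\varepsilon$, we obtain
\[
v\ge(1-\beta_0)(\beta_0^{-2}-u)-O(\varepsilon).
\]
If $\kappa\le6/5$, the main term is $\frac56(36-u)>\frac{81}4$. If $\kappa>6/5$, it equals
\[
\frac{\kappa^2(2-\kappa)}{(\kappa-1)^2}
=\frac{81}4-7\kappa^2+\frac{(\kappa-\frac32)^2(7\kappa^2+6\kappa-9)}{(\kappa-1)^2},
\]
and the last fraction is nonnegative. This proves \eqref{eq:point}.

\emph{Step 3: integration.} Let $\Delta(t)=\max\{0,\frac{81}4-7\bar u-\bar v\}$. Since $u,v\ge0$ everywhere, \eqref{eq:point} gives $\Delta(t)\le O(\varepsilon)+\frac{81}4p(t)$. As $\varepsilon$ is arbitrary, $\int_\e^T\Delta\,dt=o(1)$. Now \eqref{eq:ode} becomes
\[
t\bar u'\le9\big(\bar u-\tfrac94\big)+\Delta.
\]
Equivalently, $\big(t^{-9}(\bar u-\frac94)\big)'\le t^{-10}\Delta$. Integrating from $t$ to $T$ and using $\bar u(T)\ge0$, we get
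\[
\bar u(t)\ge\tfrac94-\tfrac94(t/T)^9-o(1),\qquad \e\le t\le T.
\]
For $1\le t\le\e$, \eqref{eq:slope} gives $\bar u(t)\ge\bar u(\e)-(\e-t)$. By \eqref{eq:heat},
\begin{align*}
\frac{h(T)-h(1)}n&\ge\int_1^\e\frac{t-\e+\frac94}{2t^2}\,dt+\int_\e^\infty\frac{9\,dt}{8t^2}\\
&\quad-\frac2T-o(1)\\
&=\frac{17}8-\frac\e2-\frac2T-o(1).
\end{align*}
Here $\frac{17}8-\frac\e2-\frac2T>0.76583$, whereas $\log2.1505<0.76571$. By Lemma~\ref{lem:start} and \eqref{eq:hV}, this contradicts \eqref{eq:dense}.
\end{proof}

\subsection{A Random Norm}

Let $\delta$ be as in Lemma~\ref{lem:hidden}. Let $\Pi$ be the Poisson point process on $\R^n$ with the finite intensity measure
\[
\mu=\e^{-\delta n/2}\int_\e^{T+1}\e^{n/(2t)}\gamma_t\,dt,
\]
and define
\begin{equation}
K=\conv\big(\cB\cup\Pi\cup(-\Pi)\big).
\label{eq:body}
\end{equation}
For a unit vector $w$, the Gaussian tail bound gives
\begin{equation}
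\mu\{z:|\ip wz|>\sqrt n\}\le T\e^{-\delta n/2}.
\label{eq:cap}
\end{equation}

On the other hand, for $\Lambda$ and $W$ as in Lemma~\ref{lem:hidden},
\begin{equation}
\mu\big(\cH(W)\setminus\cB\big)\ge\e^{\delta n/3}.
\label{eq:mass}
\end{equation}
To see this, take $t$ from that lemma. Chernoff's bound gives
\[
\gamma_t(\cB)\le(\e/t)^{n/2}\e^{-n/(2t)}\le\e^{-n/(2t)}.
\]
For $t'\in[t,t+1/n]$ we have $\e^{n/(2t')}f_{t'}\ge\frac14\e^{n/(2t)}f_t$. So the left side of \eqref{eq:mass} is at least $\e^{-\delta n/2}(\e^{\delta n}-1)/(4n)$.

\begin{lemma}
\label{lem:volume}
With probability $1-o(1)$, $\vol K\le\e\vol\cB$ and $K\subseteq C\cB$.
\end{lemma}

\begin{proof}
Write $\mathsf s_K(w)=\max_{x\in K}\ip wx$. For a fixed unit vector $w$,
\[
\E\,\mathsf s_K(w)-\sqrt n\le\int\big(|\ip wz|-\sqrt n\big)_+d\mu(z)\le C\e^{-\delta n/2}.
\]
By Markov's inequality, the average of $\mathsf s_K$ over the unit sphere is at most $(1+1/n)\sqrt n$ with probability $1-o(1)$. Urysohn's inequality \cite{BGVV} states that $\vol K$ is at most the volume of the ball having this average as its radius. This proves the first claim. For the second, $\mu$ has total mass at most $T\e^n$, so the Gaussian tail gives $\mu(\R^n\setminus C\cB)=o(1)$ for a large enough constant $C$.
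\end{proof}

Put $N=\lfloor\e^{\delta n/4}\rfloor$.

\begin{lemma}
\label{lem:one}
Fix a lattice $\Lambda$ satisfying \eqref{eq:dense} and a decoder $D$ that makes at most $N$ oracle calls per input. With probability at least $1-4^{-N}$, the pair $(\Lambda,D)$ does not correct $K$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ has minimum distance at least $2\sqrt n$, since otherwise no decoder corrects $\cB\subseteq K$. We reveal $\Pi$ in $10N$ rounds. At the start of a round, $\Pi$ is known on a Borel set $E$ with $\mu(E)\le20N$; initially $E$ is empty. Conditionally on what has been revealed, $\Pi$ is still a Poisson process of intensity $\mu$ outside $E$. Let $K_E$ be defined by \eqref{eq:body} with $\Pi\cap E$ in place of $\Pi$.

For $z\in\R^n$, let $\bar z$ be its representative modulo $\Lambda$ in a fixed fundamental parallelepiped. Run $D$ on $\bar z$ with the oracle of $K_E$. For each query $q\ne0$, record a unit vector $w$ with
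\begin{equation}
\ip wq=\|q\|_{K_E}\,\mathsf s_{K_E}(w).
\label{eq:normal}
\end{equation}
For definiteness, take the normalized shortest subgradient of the norm at $q$. Record also the direction of the error estimate $\bar z-D(\bar z)$, if it is nonzero. After padding, these vectors form a probe list $W$ of length $N+1$.

By \eqref{eq:mass}, we can choose a set $S\subseteq\cH(W)\setminus(\cB\cup E)$ with $\mu(S)=1$. Reveal $\Pi\cap S$. With probability $\e^{-1}$ it consists of a single point $z$. In that case, reveal $\Pi$ also on
\[
U=\{x\notin E\cup S:\ |\ip wx|>\sqrt n\text{ for some }w\in W(z)\}.
\]
By \eqref{eq:cap}, $\mu(U)\le1$, so $U$ contains no point of $\Pi$ with probability at least $\e^{-1}$. Call the round \emph{successful} if both events occur. Finally, add the revealed sets to $E$, which increases $\mu(E)$ by at most $2$.

Consider a successful round, with $E$ as at its start. Every point $x\in\Pi\setminus E$, including $z$ itself, satisfies $|\ip wx|\le\sqrt n$ for all $w\in W(z)$. Since $\cB\subseteq K_E$, it follows that $\mathsf s_K(w)=\mathsf s_{K_E}(w)$ for these $w$. By \eqref{eq:normal} and $K\supseteq K_E$, each query made on input $\bar z$ has $\|q\|_K=\|q\|_{K_E}$. So $D$ behaves identically on $\bar z$ under the two oracles.

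The input $\bar z$ is a lattice point plus the error $z\in K$. If $D$ decoded it correctly, its error estimate would be $z$, and $z/|z|$ would belong to $W(z)$. Since $z\in\cH(W)$, this would give $|z|\le\sqrt n$, contrary to $z\notin\cB$. Hence $D$ errs.

Each round is successful with conditional probability at least $\e^{-2}$, and $(1-\e^{-2})^{10}<1/4$.
\end{proof}

Now take any family of at most $2^N$ pairs $(\Lambda,D)$ whose decoders make at most $N$ calls. By Lemmas~\ref{lem:volume} and~\ref{lem:one} and the union bound, some realization of $K$ satisfies the conclusions of Lemma~\ref{lem:volume} and is corrected by no pair of the family that obeys \eqref{eq:dense}. Every other pair has
\[
V(\Lambda)>2.1505^n(2\pi\e)^{n/2}\ge2.15^n\vol K
\]
for large $n$. This gives the second main result.

\begin{theorem}
\label{thm:conv}
There are absolute constants $c,C>0$ such that the following holds for all large $n$, with $N=\lfloor2^{cn}\rfloor$. Let $\mathcal F$ be any family of at most $2^N$ pairs $(\Lambda,D)$ in dimension $n$, in which each decoder makes at most $N$ oracle calls per input. Then there is a symmetric convex body $K$ with $\cB\subseteq K\subseteq C\cB$ such that every pair in $\mathcal F$ that corrects $K$ has
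\[
g(\Lambda,K)>2.15.
\]
In particular, one body $K$ works for all such pairs that can be specified, in a fixed programming language, by fewer than $N$ bits.
\end{theorem}

\begin{remark}
The obstruction lies in decoding alone. The same $K$ is packed by a lattice of gap $2+o(1)$, by the Minkowski--Hlawka theorem. After a dilation by $1+1/n$, a reduced basis of that lattice can be rounded to polynomially many bits. The lattice can be decoded by testing its at most $(C+1)^n$ points in $y+C\cB$. So the exponential order of the number of calls in Theorem~\ref{thm:conv} cannot be improved.
\end{remark}

\begin{remark}
In decibels, the Minkowski--Hlawka lattices are $6.02$ dB from the volume bound. For the norm of Theorem~\ref{thm:conv}, every efficiently decodable lattice is more than $6.64$ dB from it. Its packing density is therefore below $2^{-1.1n}$.
\end{remark}

\section{Conclusions}
\label{sec:concl}

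We have determined, up to the constant in the exponent, how dense an efficiently decodable lattice can be in a general norm. A multilevel lattice with multistage decoding attains density $2^{-O(n)}$ for every symmetric convex body. For some bodies, no lattice with an efficient decoder comes within a factor $2^{0.1n}$ of the Minkowski--Hlawka density.

We have not found the optimal gap. It lies between $2.15$ and the constant of Theorem~\ref{thm:ach}, which is large because it includes the constant of the slicing theorem. Theorem~\ref{thm:conv} is a statement about oracle access to a norm with a long description. It gives no lower bound for a fixed explicit norm such as the Euclidean one. Whether a similar loss occurs for norms computed by small circuits, under a complexity assumption, remains open.

\end{document}
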